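\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,mathpazo,amsmath,amssymb,amsthm,tcolorbox}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newenvironment{open}{\begin{tcolorbox}[colback=gray!7,colframe=black]\textbf{Open Question:}}{\end{tcolorbox}}
\renewcommand{\paragraph}[1]{\smallskip\noindent\textbf{#1}}

\title{Linear Makespan for Preemptive Flow Shops and Acyclic Job Shops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
No job shop schedule is shorter than the largest machine load $C$ or the largest job length $D$. Leighton, Maggs and Rao proved that makespan $O(C+D)$ is attainable when operations have unit length and the shop is \emph{acyclic}, meaning that no job visits a machine twice. For arbitrary lengths this bound fails, and it has been open since 1998 whether preemption restores it.

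We show that it does. Every acyclic job shop, and hence every flow shop, has a preemptive schedule of makespan $O(C+D)$, which can be found in polynomial time. This gives the first constant-factor approximation for these problems. The proof replaces the order of operations by a union of matroid constraints. For general job shops, we reduce the bound on the ratio between the optimal preemptive makespan and $C+D$ from $O(\log m/\log\log m)$ to $O(\log\log m)$, where $m$ is the number of machines.
\end{abstract}

\section{Introduction}\label{sec:intro}
In a job shop, each job must visit a prescribed sequence of machines, and each machine serves one job at a time. The model describes both production lines and messages that travel along fixed routes in a network. It has two evident lower bounds on the makespan: the \emph{congestion} $C$, which is the largest load of a machine, and the \emph{dilation} $D$, which is the largest length of a job. A celebrated theorem of \citet{LMR94} says that makespan $O(C+D)$ is achievable if all operations have unit length and no job visits a machine twice.

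However, operations usually differ in length, and then all known guarantees lose an unbounded factor.
\begin{itemize}
\item \citet{SSW94} obtain schedules within a polylogarithmic factor of $C+D$ for every job shop.
\item \citet{FS02} show that, without preemption, a nearly logarithmic loss is unavoidable in acyclic shops. \citet{MS11} extend this to \emph{flow shops}, where all jobs visit the machines in a common order.
\item With preemption, no superconstant loss is known to be necessary. For acyclic shops, \citet{FS02} prove an upper bound of $O((C+D)\log\log(C+D))$.
\item For general shops with preemption, \citet{BKS06} achieve makespan $O((C+D)\log m/\log\log m)$ on $m$ machines.
\end{itemize}
To our knowledge, the last two bounds have not been improved.\footnote{The scheduling, queueing and discrepancy literature is cited from memory. The proofs of our two theorems do not depend on it.} Whether preemptive flow shops and job shops admit constant-factor approximations is a well-known open problem; see \citet{MS11}. We study the following question.
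\begin{quote}
\emph{When operations have arbitrary lengths, is preemption enough to achieve makespan $O(C+D)$?}
\end{quote}

\subsection{Our Results}
Our main result (Theorem~\ref{thm:main}) answers this question positively for all acyclic job shops, with a polynomial-time algorithm. It yields constant-factor approximations for makespan and for total weighted completion time.

One step of the proof resembles the \emph{alternate worlds} technique of \citet{CES24}. They extend the fairness of maximum Nash welfare (MNW) allocations to a non-matroidal constraint by writing it as a union of matroid constraints, one for each way of placing goods into auxiliary categories. We place operations into time windows, after which each machine faces a laminar matroid constraint. In their setting every world contains a fair solution. In ours a world may be overloaded, so the main work is to select a good one. For this we use a balancing argument in place of the Nash objective.

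We then consider general job shops, where a job may return to a machine arbitrarily often. A lottery that implements the MNW division of each machine gives schedules of makespan $O((C+D)\log\log m)$ (Theorem~\ref{thm:general}). This second result is existential, and it does not reach a constant factor.

\section{Preliminaries}\label{sec:prelims}
There are $n$ \emph{jobs} and $m$ \emph{machines}. A job is a sequence of \emph{operations}. Operation $o$ has a machine and a positive integer length $p_o$, and consists of $p_o$ \emph{units}. Let $p_{ij}$ be the total length of job $j$'s operations on machine $i$, and let $D_j=\sum_i p_{ij}$. The congestion is $C=\max_i\sum_j p_{ij}$ and the dilation is $D=\max_j D_j$. The shop is \emph{acyclic} if each job has at most one operation on each machine.

\subsection{Schedules}
A \emph{slot} is an interval $[t,t+1)$ with $t$ a nonnegative integer. A \emph{(preemptive) schedule} assigns a slot to each unit, so that units on the same machine get distinct slots and the units of each job get increasing slots. Its \emph{makespan} is the end of its last slot. We thus preempt only at integer times. The lower bound $\max(C,D)$ holds even if preemption is allowed at arbitrary times, so our guarantees cover that model too.

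\subsection{Timetables}
An interval is \emph{dyadic} if it equals $[a2^k,(a+1)2^k)$ for integers $a,k\ge0$. Any two dyadic intervals are nested or disjoint.

\begin{definition}[Timetable]
A \emph{timetable} gives each operation $o$ an interval of slots $W_o$, its \emph{window}, so that the windows of each job are disjoint and appear in the order of its operations. Its \emph{horizon} is the end of its last window.
\end{definition}

\begin{definition}[$K$-bounded timetable]
A timetable is \emph{$K$-bounded} if all its windows are dyadic and, for every machine $i$ and dyadic interval $J$, the operations $o$ on $i$ with $W_o\subseteq J$ have total length at most $K|J|$.
\end{definition}

\section{Linear Makespan From Time Windows}\label{sec:main}

\begin{theorem}\label{thm:main}
Every acyclic job shop has a preemptive schedule of makespan $O(C+D)$. Such a schedule can be computed in deterministic polynomial time.
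\end{theorem}

We make no attempt to optimize the constant, which is large.

\subsection{A Union of Matroid Constraints}
Each timetable defines a world, in which every unit must be placed inside its window and units on a common machine must get distinct slots. Any such placement is a schedule, and every schedule arises in some world. Within a world, the order of operations imposes no further condition, so the machines can be treated separately. On each machine, the sets of units that can be placed form a transversal matroid. If the windows are dyadic, this matroid is laminar, with one category for each dyadic interval. We need the following consequence, a special case of the classical criterion of \citet{Horn74}.

\begin{lemma}\label{lem:world}
Let $K$ be a positive integer. A $K$-bounded timetable with horizon $H$ can be turned into a schedule of makespan at most $KH$ in polynomial time.
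\end{lemma}
\begin{proof}
Replace every slot by $K$ slots. On each machine, take the operations in nondecreasing order of window length, and give each operation $o$ the earliest $p_o$ free slots in its stretched window. Every previously treated window that meets $W_o$ is contained in $W_o$. By $K$-boundedness, enough free slots remain. Each operation creates at most three new interval endpoints, so the schedule has polynomial size as a list of intervals.
\end{proof}

This is where preemption helps: long operations do not count against the capacity of short intervals.

\subsection{Balancing Constraints of All Sizes}
We will choose a timetable by repeatedly halving the range of times available to each operation. At a given scale, long operations create constraints on few variables, and short operations create constraints on many. We need all of them to hold together, each with an error that depends only on its own size.

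The next lemma provides this. Its proof uses a quadratic correction term as in \citet{BLV22}, together with a largest-eigenvalue potential, an idea we recall from the 2026 work of Guo, Fang and Lu on the Koml\'os conjecture. We claim no novelty for this method, but give a complete proof.

\begin{lemma}\label{lem:balance}
Consider finitely many rows $a_r\in\{-1,0,1\}^\nu$, with supports $S_r$ and numbers $s_r\ge\max(|S_r|,10^8)$. Suppose that $\sum_{r:\,b\in S_r}s_r^{-4}\le1$ for every column $b$. Then some $x\in\{-1,1\}^\nu$ satisfies $a_r\cdot x\le3s_r^{3/4}$ for all $r$, and such an $x$ can be found in polynomial time.
\end{lemma}
\begin{proof}
Put $\theta_r=s_r^{-1/4}$ and $\gamma_r=\theta_r/36$, and define
\[
\phi_r(x)=\exp\Big(\gamma_r\Big(a_r\cdot x+\theta_r\sum_{b\in S_r}(1-x_b^2)-2s_r^{3/4}\Big)\Big).
\]
Add an auxiliary row $0$, with $S_0$ the set of all columns, $\phi_0\equiv1/\nu$, $a_0=0$ and $\gamma_0=\theta_0=0$.

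Let $A$ be a set of at least four columns, which we call \emph{open}. Row $r$ is \emph{active} if $|S_r\cap A|\ge4$. Let $e_r\in\mathbb R^A$ be the indicator vector of $S_r\cap A$, and let $\lambda_A(x)$ be the largest eigenvalue of
\[
G_A(x)=\sum_{r\text{ active}}\phi_r(x)\,e_re_r^\top .
\]
This matrix is positive semidefinite, and row $0$ makes all its entries positive. By Perron's theorem, $\lambda_A(x)$ is simple and has a positive eigenvector. In particular, it is smooth in $x$.

\smallskip\noindent\emph{Claim. For every $x\in[-1,1]^\nu$ there is a nonzero $h\in\mathbb R^A$ such that $f(t)=\lambda_A(x+th)$ either is constant or satisfies $f'(0)=0$ and $f''(0)<0$.}
\smallskip

If some open column lies in no active row other than $0$, its unit vector makes $f$ constant. So assume that there is no such column. Let $\lambda=\lambda_1>\lambda_2\ge\cdots\ge0$ be the eigenvalues of $G=G_A(x)$, with orthonormal eigenvectors $v_1,v_2,\dots$ and $v_1>0$. Below, sums over $r$ range over active rows, and $\phi_r$ means $\phi_r(x)$. Define
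\[
g_r=\gamma_r\sum_{b\in S_r\cap A}(a_{rb}-2\theta_rx_b)h_b,\qquad
c_r=\gamma_r\theta_r\sum_{b\in S_r\cap A}h_b^2,
\]
so that $\phi_r(x+th)=\phi_r\exp(tg_r-t^2c_r)$. With $\omega_r=\phi_r(e_r\cdot v_1)^2>0$, put
\[
Q(h)=\sum_r\omega_rg_r^2,\qquad E(h)=\sum_r\omega_rc_r,\qquad G'=\sum_r\phi_rg_r\,e_re_r^\top.
\]
The perturbation formulas for a simple eigenvalue give
\begin{equation}\label{eq:perturb}
f'(0)=v_1^\top G'v_1,\qquad
\frac{f''(0)}2=\frac{Q(h)}2-E(h)+\sum_{k\ge2}\frac{(v_k^\top G'v_1)^2}{\lambda-\lambda_k}.
\end{equation}

Since active rows have at least four open columns,
\[
\operatorname{tr}G=\sum_r\phi_r|S_r\cap A|\le\frac14\sum_r\phi_r|S_r\cap A|^2=\frac14\mathbf 1^\top G\mathbf 1\le\frac{\lambda|A|}4 .
\]
Hence at most $|A|/2$ eigenvalues exceed $\lambda/2$. For each of these, including $\lambda_1$, require $v_k^\top G'v_1=0$. These conditions are linear in $h$. They define a subspace $U$ of dimension at least $|A|/2$, on which $f'(0)=0$.

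Next we bound the sum in \eqref{eq:perturb} for $h\in U$. Let $V$ be the matrix with rows $\sqrt{\phi_r}\,e_r^\top$, so that $G=V^\top V$. Let $y$ have entries $y_r=\sqrt{\omega_r}\,g_r$. Then $v_k^\top G'v_1=(Vv_k)\cdot y$, and the vectors $Vv_k$ are orthogonal with squared norms $\lambda_k$. Every nonzero term of the sum has $0<\lambda_k\le\lambda-\lambda_k$. By Bessel's inequality, the sum is therefore at most $\|y\|^2=Q(h)$. Thus
\begin{equation}\label{eq:second}
f''(0)/2\le\tfrac32Q(h)-E(h)\qquad\text{for all }h\in U.
\end{equation}

The form $E$ is diagonal and, by our assumption, positive definite. As $|a_{rb}-2\theta_rx_b|\le3$, the diagonal entries of $Q$ satisfy
\[
Q_{bb}\le9\sum_{r:\,b\in S_r}\omega_r\gamma_r^2=E_{bb}/4 .
\]
In coordinates where $E$ is the identity, $Q$ is thus positive semidefinite with trace at most $|A|/4$. An orthonormal basis of $U$ in these coordinates has at least $|A|/2$ members, so one of them satisfies $Q(h)\le E(h)/2$. By \eqref{eq:second}, it has $f''(0)<0$. This proves the claim.

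\smallskip
We now construct $x$. If $\nu\le3$, any signs will do. Otherwise, start at $x=0$ with all columns open. For $r\ne0$ we have $\phi_r(0)\le\exp(-\sqrt{s_r}/36)\le s_r^{-5}$, because $s_r\ge10^8$. Hence every row sum of $G_A(0)$ is at most $2$, and $\lambda_A(0)\le2$.

While $|A|\ge4$, consider the points of $[-1,1]^\nu$ that agree with $x$ outside $A$ and have $\lambda_A\le2$. Move $x$ to a point of maximum Euclidean norm in this compact set. Some open coordinate now equals $\pm1$: otherwise, the claim would put both $x+th$ and $x-th$ in the set for small $t>0$, and one of them has larger norm. Remove that coordinate from $A$. This replaces $G_A$ by a principal submatrix and possibly deletes some terms, so $\lambda_A$ does not increase. When three open coordinates remain, give them arbitrary signs.

While a row $r\ne0$ is active, $4\phi_r(x)\le\lambda_A(x)\le2$, and so $a_r\cdot x\le2s_r^{3/4}$. This bound thus holds at the point where $r$ becomes inactive. It also holds at the start if $r$ is never active. Afterwards at most three coordinates in $S_r$ change, so at the end $a_r\cdot x\le2s_r^{3/4}+6\le3s_r^{3/4}$. Appendix~\ref{app:time} gives the polynomial-time implementation.
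\end{proof}

\subsection{Choosing a World}
Like \citet{LMR94} and \citet{Rot13}, we delay blocks of consecutive operations at many scales. Our blocks are defined by the \emph{squared} lengths of their operations. This keeps the total waiting time linear, and it also limits the number of constraints in which a block appears.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Round all lengths up to powers of two, which at most doubles $C$ and $D$. The added units can be discarded at the end. Let $T$ be the least power of two with $T\ge\max(C,D)$. By Lemma~\ref{lem:world}, it suffices to find a $(2\cdot10^8)$-bounded timetable with horizon at most $6T$.

\paragraph{Blocks.} The \emph{scales} are $\ell\in\{1,2,4,\dots,T\}$. At scale $\ell$, give operation $o$ weight $(p_o/\ell)^2$ if $p_o\le\ell$, and weight $0$ otherwise. Divide each job into \emph{$\ell$-blocks} by scanning its operations in order and closing a block as soon as its weight is at least $1$. Every block has weight below $2$, and the number of boundaries between a job's $\ell$-blocks is at most its total weight. So, for each job,
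\begin{equation}\label{eq:gaps}
\sum_\ell\ell\cdot(\text{number of boundaries at scale }\ell)\le\sum_o\sum_{\ell\ge p_o}\frac{p_o^2}{\ell}\le2\sum_op_o\le2T.
\end{equation}
Let $B_\ell(o)$ be the $\ell$-block containing $o$. The first operation of each job gets \emph{base time} $\beta_o=0$. If $o'$ immediately follows $o$, set
\[
\beta_{o'}=\beta_o+2p_o+\sum_{\ell:\,B_\ell(o)\ne B_\ell(o')}\ell .
\]
By \eqref{eq:gaps}, $\beta_o+2p_o\le4T$ for all $o$.

\paragraph{Timetables from bits.} Suppose that every block $B$ of every scale has its own bit $z_B\in\{0,1\}$. For $\ell\in\{1,2,4,\dots,2T\}$, define
\[
\alpha_\ell(o)=\beta_o+\sum_{\text{scales }\ell'\ge\ell}\ell'z_{B_{\ell'}(o)},\qquad I_\ell(o)=[\alpha_\ell(o),\,\alpha_\ell(o)+\ell).
\]
For $\ell\le T$, the interval $I_\ell(o)$ is the left or right half of $I_{2\ell}(o)$, according to the bit of $B_\ell(o)$. Hence $\sigma_o:=\alpha_1(o)$ lies in every $I_\ell(o)$.

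Let $W_o$ be the dyadic interval of length $p_o$ whose left endpoint lies in $[\sigma_o,\sigma_o+p_o)$. Then $W_o\subseteq[\sigma_o,\sigma_o+2p_o)\subseteq[0,6T)$. Suppose $o'$ immediately follows $o$. Their delays at scale $\ell$ are equal if they share an $\ell$-block, and differ by at most $\ell$ otherwise. The base times therefore ensure $\sigma_{o'}\ge\sigma_o+2p_o$. Thus every choice of bits gives a timetable with horizon at most $6T$.

\paragraph{Choosing the bits.} Let $\rho_{i,p}$ be the total length of the operations of length $p$ on machine $i$, divided by $2T$. Note that $\sum_p\rho_{i,p}\le1/2$. Let $N_\ell(i,p,t)$ count the operations $o$ of length $p$ on machine $i$ with $t\in I_\ell(o)$. We fix the bits from the largest scale to the smallest, maintaining that
\begin{equation}\label{eq:invariant}
\frac p\ell\,N_\ell(i,p,t)\le\rho_{i,p}+10^7\Big(\frac p\ell\Big)^{1/4}
\end{equation}
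for every machine $i$, power of two $p\le\ell$, and multiple $t$ of $p$. For $\ell=2T$, this holds by the definition of $\rho_{i,p}$.

Assume \eqref{eq:invariant} for $2\ell$. We apply Lemma~\ref{lem:balance} with a column for each $\ell$-block, and a row for each triple $r=(i,p,t)$ as above with $N_{2\ell}(r)>0$. For each operation $o$ counted by $N_{2\ell}(r)$, the entry of $a_r$ in column $B_\ell(o)$ is $+1$ if $t$ is in the right half of $I_{2\ell}(o)$, and $-1$ if it is in the left half. All other entries are zero. Because the shop is acyclic, these operations belong to distinct jobs, and hence to distinct blocks. With $x_B=2z_B-1$, we have
\begin{equation}\label{eq:halve}
N_\ell(r)=\tfrac12\big(N_{2\ell}(r)+a_r\cdot x\big).
\end{equation}

Write $R=\ell/p$ and set $s_r=10^8R$. By the inductive assumption, the support of $a_r$ has size $N_{2\ell}(r)\le2R(\frac12+10^7)\le s_r$. An $\ell$-block has weight below $2$, so it contains at most $2R^2$ operations of length $p$. Each of them appears in $2R$ rows, one for each multiple of $p$ in $I_{2\ell}(o)$. Hence every column $B$ satisfies
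\[
\sum_{r:\,B\in S_r}s_r^{-4}\le\sum_{R\in\{1,2,4,\dots\}}\frac{4R^3}{(10^8R)^4}\le1 .
\]
Lemma~\ref{lem:balance} gives signs with $a_r\cdot x\le3\cdot10^6R^{3/4}$ for all $r$. By \eqref{eq:halve},
\[
\frac{N_\ell(r)}R\le\frac{N_{2\ell}(r)}{2R}+1.5\cdot10^6R^{-1/4}\le\rho_{i,p}+(2^{-1/4}+0.15)\,10^7R^{-1/4}.
\]
Since $2^{-1/4}<0.85$, this proves \eqref{eq:invariant} for $\ell$.

\paragraph{Boundedness.} Fix a machine $i$ and a dyadic interval $J=[u,u+\ell)$. If $\ell>T$, the entire load of $i$ is at most $|J|$. Otherwise, consider an operation $o$ on $i$ with $W_o\subseteq J$. Then $p_o\le\ell$ and $|\sigma_o-u|<\ell$. The interval $I_\ell(o)$ contains $\sigma_o$ and exactly one multiple of $\ell$, which must be $u-\ell$, $u$ or $u+\ell$. By \eqref{eq:invariant}, the total length of all such operations is at most
\[
\sum_{t\in\{u-\ell,u,u+\ell\}}\ \sum_{p\le\ell}p\,N_\ell(i,p,t)\le3\ell\Big(\frac12+\frac{10^7}{1-2^{-1/4}}\Big)\le2\cdot10^8\,|J| .
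\]

\paragraph{Running time.} There are $O(\log T)$ scales. If the shop has $\mu$ operations, rows with $R>\mu^2$ are satisfied by all signs and can be omitted. At most $2\mu^3$ rows remain at each scale. The algorithm is therefore polynomial even when lengths are written in binary.
\end{proof}

\subsection{Implications}
The standard doubling argument \citep{HSSW97} turns Theorem~\ref{thm:main} into a guarantee for each job. Here job $j$ may also have a release date $r_j\ge0$, before which it cannot start.

\begin{corollary}\label{cor:deadlines}
In an acyclic shop, let $d_j\ge r_j+D_j$ be target times. Suppose that, for every $d>0$, the jobs with $d_j\le d$ put load at most $2d$ on each machine. Then a schedule that completes every job $j$ by time $O(d_j)$ can be found in polynomial time.
\end{corollary}
\begin{proof}
For $k\ge0$, the jobs with $2^{k-1}<d_j\le2^k$ have congestion and dilation at most $2^{k+1}$. By Theorem~\ref{thm:main}, they have a schedule of makespan at most $c2^k$, for an absolute integer $c\ge1$. Run it during $[c2^k,c2^{k+1})$, by which time these jobs have been released.
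\end{proof}

\paragraph{Implication for weighted completion time.} Minimize $\sum_jw_jd_j$ subject to $d_j\ge r_j+D_j$ and $\sum_{j\in S}p_{ij}d_j\ge\frac12(\sum_{j\in S}p_{ij})^2$ for all machines $i$ and job sets $S$. This standard relaxation is valid for preemptive schedules and solvable in polynomial time \citep{HSSW97}. Taking $S=\{j:d_j\le d\}$ verifies the condition of Corollary~\ref{cor:deadlines}. We obtain a constant-factor approximation for total weighted completion time in preemptive acyclic shops with release dates.

\paragraph{Implication for fair rates.} Without release dates, consider any rates $y_j>0$ with $D_jy_j\le1$ for all $j$ and $\sum_jp_{ij}y_j\le1$ for all $i$, such as the rates that maximize Nash welfare under these constraints. They ignore the order of operations. Nevertheless, Corollary~\ref{cor:deadlines} with $d_j=1/y_j$ completes every job by time $O(1/y_j)$.

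\paragraph{Implication for repeated visits.} Suppose that each job visits each machine at most $k$ times. Making $k$ copies of each machine yields an acyclic shop, and splitting every slot into $k$ slots merges the copies again. The resulting makespan is $O(k(C+D))$.

\section{Lotteries for General Job Shops}\label{sec:general}
When visits are unrestricted, one block can contribute many operations to the same row, and the preceding proof breaks down. We use a different argument.

\begin{theorem}\label{thm:general}
Every job shop with $m$ machines has a preemptive schedule of makespan $O((C+D)\log\log(4m))$.
\end{theorem}

We work in a slightly broader model. A \emph{conflict system} consists of jobs, each a sequence of unit \emph{steps}, and a graph of conflicts between steps of different jobs. Its \emph{degree} is the maximum degree of this graph. A schedule puts each job's steps in increasing slots and conflicting steps in distinct slots. A job shop is a conflict system of degree at most $C$.

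\subsection{A Lottery Over Partial Schedules}

\begin{definition}[Spread]
A random set $F$ of jobs is \emph{$q$-spread} if $\Pr[A\subseteq F]\le q^{|A|}$ for every set $A$ of jobs.
\end{definition}

\begin{lemma}\label{lem:lottery}
Let $T$ be a positive integer. In a conflict system with degree at most $T$ and at most $T$ steps per job, there is a $\frac1{16}$-spread set $F$ such that the jobs outside $F$ can always be scheduled in $L=2^{17}T$ slots.
\end{lemma}

In a job shop, the construction keeps the $k$ jobs present at a machine in a uniformly random stack. Ex ante, each is on top with probability $1/k$, which is the MNW division of the machine. Ex post, the machine serves at most one job per slot. This is a discrete version of the product-form queueing networks of \citet{Kel79}, with stacks generalized to the heaps of \citet{Vie86}.

\begin{proof}
Give each job a cycle of \emph{positions}: $L$ resting positions, followed by two positions $(o,1),(o,2)$ for each of its steps $o$, in order. A job that is not resting is \emph{busy}. A \emph{state} consists of a position for each job and an acyclic orientation of the conflicts among the currently occupied steps. We read an oriented edge as saying that one job is \emph{above} the other. A job is \emph{free} if no job is above it. In particular, resting jobs are free.

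Define a map $\tau_j$ on states as follows. If job $j$ is not free, nothing changes. Otherwise, $j$ advances one position on its cycle and is placed above all jobs with which it now conflicts. A state in which $j$ is free is specified by an arbitrary state of the other jobs and an arbitrary position of $j$. On these states, $\tau_j$ shifts that position cyclically. Hence $\tau_j$ is a bijection.

Start from a uniformly random state and run $L$ rounds, each of which applies $\tau_1,\dots,\tau_n$ in order. The final state is also uniform. Execute step $o$ in the $t$-th slot if its job moves from $(o,1)$ to $(o,2)$ in round $t$. Conflicting steps cannot be executed in the same round: both would be occupied when the round begins, and the job that moves first would remain above the other.

Let $F$ be the set of jobs that are busy in the initial or the final state. Any other job leaves its resting positions within the $L$ rounds and returns to them, so it executes all its steps in order. It remains to show that $F$ is spread.

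Let $N$ be the set of all jobs, and let $Z(S)$ be the number of states on a job set $S$. Fix a set $A$ of $a\ge1$ jobs and a state in which all of them are busy. Let $B$ be the smallest superset of $A$ that contains every job above one of its members, and put $b=|B|$. All conflicts between $B$ and $N\setminus B$ are oriented with $B$ above. The state is therefore determined by its restrictions to these two sets. Given $B$, the second restriction has $Z(N\setminus B)\le Z(N)/L^b$ possibilities, where the inequality follows by letting all jobs of $B$ rest.

We count the possibilities for $B$ and the first restriction together. The \emph{height} of a job in $B$ is the length of the longest downward path from it within $B$. Heights determine the orientation. Jobs of height zero belong to $A$, and every other job can choose as its parent a conflicting job of height one less. So the restriction is determined by a rooted forest on $b$ positions. For a forest with $k$ roots, there are at most $\binom ak(2T)^k$ choices of roots. Each position conflicts with at most $2T$ positions, so a breadth-first search describes the rest of the forest by marking $b-k$ of $2Tb$ potential edges. Since $\binom{2Tb}{b-k}\le(2T)^{b-k}e^b$, there are at most $2^a(2eT)^b$ possibilities in total. In a uniform state, therefore,
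\[
\Pr[\text{all of $A$ are busy}]\le2^a\sum_{b\ge a}(2eT/L)^b\le(8eT/L)^a\le2^{-12a}.
\]
If $A\subseteq F$, then at least half of $A$ is busy in one of two uniform states. Thus $\Pr[A\subseteq F]\le2\cdot2^a\cdot2^{-6a}\le16^{-a}$.
\end{proof}

\begin{corollary}\label{cor:log}
A conflict system with $n$ jobs, degree $\Delta$ and at most $H$ steps per job has a schedule of makespan $O(H+\Delta\log(2n))$.
\end{corollary}
\begin{proof}
The case $\Delta=0$ is trivial. Otherwise, cut each job into at most $s=\lceil H/\Delta\rceil$ segments of at most $\Delta$ steps. Run $k=2s+\lceil\log_2(2n)\rceil$ phases, each applying Lemma~\ref{lem:lottery} to the first unfinished segments of the jobs. A job that remains unfinished has failed in at least $k/2$ phases. This has probability at most $2^k16^{-k/2}<1/n$, so in some outcome all jobs finish.
\end{proof}

\subsection{Scheduling the Remaining Jobs}
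After a few lotteries, the strong interactions among the remaining jobs fall into small components, as in the method of \citet{Beck91}. We then treat each component as a single job.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $T=\max(C,D)$. As long as two jobs have length at most $T/2$, concatenate them. This only adds constraints, and it keeps the congestion and dilation at most $T$. The total length of the jobs is at most $mT$, so afterwards $n\le2m+1$.

Put $k=\lceil\log_2(4m)\rceil$. Call job $j$, and its units on machine $i$, \emph{heavy} on $i$ if $p_{ij}>T/k^3$, and \emph{light} on $i$ otherwise. Join two jobs by an edge if they are heavy on a common machine. A job is heavy on at most $k^3$ machines, and a machine has at most $k^3$ heavy jobs. This graph therefore has degree at most $k^6$.

Apply Lemma~\ref{lem:lottery} $O(\log k)$ times, each time to the jobs not yet scheduled. This uses $O(T\log k)$ slots and leaves a $q$-spread set $F$ with $q=1/(4ek^6)$.

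The graph has at most $n(ek^6)^k$ connected sets of size $k$. So the probability that $F$ contains one is at most $n4^{-k}$. Next, fix a machine $i$. For the jobs that are light on $i$, put $y_j=p_{ij}k^3/T\in[0,1]$, and let $X$ be the sum of $y_j$ over those in $F$. Using $4^y\le1+3y$ on $[0,1]$ and expanding the product, we get
\[
\mathbb E[4^X]\le\mathbb E\prod_j\big(1+3y_j\mathbf 1[j\in F]\big)\le\prod_j(1+3qy_j)\le e^{3qk^3}\le2 .
\]
Hence $\Pr[X>k]\le2\cdot4^{-k}$. Since $(n+2m)4^{-k}<1$, we can fix an outcome in which every component of $F$ has fewer than $k$ jobs, and every machine has at most $T/k^2$ light units from $F$.

By Corollary~\ref{cor:log}, each component on its own has a schedule of $O(T\log k)$ slots. Form a new conflict system whose jobs are the components, and whose steps are the slots of these schedules. Two steps of different components conflict if both contain a light unit on the same machine. A step contains at most $k$ units, so the degree is at most $T/k$. By Corollary~\ref{cor:log} again, this system has a schedule of makespan
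\[
O\big(T\log k+(T/k)\log(2n)\big)=O(T\log k).
\]
In each slot, a machine has at most one light unit. It also has at most one heavy unit, because its heavy jobs in $F$ belong to a single component. Splitting each slot into one for light units and one for heavy units gives a valid schedule of $F$.
\end{proof}

\section{Discussion}
Theorem~\ref{thm:main} determines the preemptive makespan of acyclic shops up to a constant factor. By the lower bounds recalled in Section~\ref{sec:intro}, it would be false without preemption, even for flow shops. Several questions remain.

\paragraph{General job shops.} We know of no instance that requires a growing factor in Theorem~\ref{thm:general}.
\begin{open}
Does every job shop have a preemptive schedule of makespan $O(C+D)$?
\end{open}

\paragraph{Computation.} Theorem~\ref{thm:general} shows that $C+D$ estimates the optimal preemptive makespan within a factor of $O(\log\log m)$. The only nonconstructive step in its proof is drawing a uniform state in Lemma~\ref{lem:lottery}. An efficient sampler would produce the schedule in time polynomial in the number of units.

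\paragraph{The constant.} A flow shop with identical jobs and unit operations needs $C+D-1$ slots, which is far below the bound our proof gives. It would be interesting to know whether unequal lengths make the best constant any worse than in the unit-length case.

\appendix
\section{Omitted Details from Section~\ref{sec:main}}\label{app:time}
We implement Lemma~\ref{lem:balance} in polynomial time by replacing norm maximization with short steps. We maintain $\lambda_A(x)\le3$, which still gives $\phi_r(x)\le1$ for active rows.

\paragraph{An eigenvalue gap.} Let $v>0$ be the top unit eigenvector of $G=G_A(x)$, with eigenvalue $\lambda$, and let $u\perp v$ be a unit vector. All entries of $G$ are at least $1/\nu$, and $v_bv_c\le1$. Hence
\[
\lambda-u^\top Gu=\frac12\sum_{b,c}G_{bc}v_bv_c\Big(\frac{u_b}{v_b}-\frac{u_c}{v_c}\Big)^2\ge\frac1{2\nu}\sum_{b,c}(u_bv_c-u_cv_b)^2=\frac1\nu .
\]
For a unit vector $h$ and $|t|\le1/\nu$, the first three derivatives of $G_A(x+th)$ have norm polynomial in the numbers of rows and columns. Given the gap, the perturbation formulas bound the first three derivatives of $\lambda_A(x+th)$ in absolute value by a polynomial $P\ge1$.

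\paragraph{One step.} Put $\delta=1/(3\nu P)$, and remove a column $b$ from $A$ as soon as $|x_b|>1-\delta$. Let $g$ and $H$ be the gradient and Hessian of $\lambda_A$ in the open coordinates. By the claim in the proof of Lemma~\ref{lem:balance}, the matrix $H+\delta^{-4}gg^\top$ has a nonpositive eigenvalue. Compute a unit vector $h$ with
\[
h^\top Hh+\delta^{-4}(g\cdot h)^2\le\delta .
\]
Then $h^\top Hh\le\delta$ and $|g\cdot h|\le\delta^2\sqrt{P+1}$. Move to whichever of $x\pm\delta h$ has larger norm. The point stays in the cube and $\|x\|^2$ grows by at least $\delta^2$. By Taylor's theorem, $\lambda_A$ grows by at most $(\sqrt{P+1}+\frac12+\frac P6)\delta^3\le\frac52P\delta^3$.

\paragraph{Termination.} There are at most $\nu/\delta^2$ steps, so $\lambda_A$ never exceeds $2+\frac52\nu P\delta<3$. At the end, round each coordinate to a nearest sign. The columns removed from $A$ change each row's value by at most $\nu\delta\le1$ in total. The final bound is therefore $2s_r^{3/4}+7\le3s_r^{3/4}$. All tolerances and the eigenvalue gap are inverse polynomial, so polynomially many bits of precision suffice.

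\end{document}
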